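\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,fancybox,algorithm,algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}[section]
\newtheorem{condition}{Condition}[section]

\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\s}{\mathbf s}
\newcommand{\g}{\mathbf g}
\newcommand{\w}{\mathbf w}
\newcommand{\cc}{\mathbf c}
\newcommand{\vv}{\mathbf v}
\newcommand{\e}{\mathbf e}
\newcommand{\br}{\mathbb R}
\newcommand{\BI}{\mathbb I}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FCal}{\mathcal F}
\newcommand{\NCal}{\mathcal N}
\newcommand{\PCal}{\mathcal P}

\title{Optimal Acceleration of Newton, Tensor and Gradient Methods\\ for Convex Optimization in Every Dimension}
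\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to constant factors, the oracle complexity of smooth convex minimization for every dimension, every accuracy and every order of smoothness. For a convex function on $\br^d$ with an $L$-Lipschitz Hessian and a minimizer within distance $R$, put $Q=LR^3/\epsilon$. The number of oracle calls needed to find an $\epsilon$-optimal solution is
\[
\Theta\left(\min\{Q^{2/7},d\}\,\bigl(1+\log_+(Q/d^{7/2})\bigr)\right).
\]
The lower bound holds for randomized algorithms that receive all derivatives at each query. The upper bound is attained by a deterministic scheme that combines momentum, a trust-region step and a center of gravity. The scheme needs $R$, but it uses no Lipschitz constant and no line search, and it certifies its own accuracy. Specialized to gradient and tensor steps, it is optimal for every H\"older class. For strongly convex functions with Lipschitz Hessians we also obtain matching bounds in every dimension. One consequence is that when $Q\ge d^4$, derivatives beyond the gradient reduce the number of calls by at most a constant factor.
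\end{abstract}

\section{Introduction}
\subsection{Motivations}
Our subject is the unconstrained problem
\begin{equation}\label{Prob:main}
f^*:=\min_{\x\in\br^d}\ f(\x),
\end{equation}
where $f$ is \emph{smooth} and \emph{convex}. Jiang, Lin and Zhang \cite{JLZ} identified two obstacles to using accelerated second-order methods for \eqref{Prob:main}: Hessians are expensive, and Lipschitz constants are unknown. They gave an adaptive scheme that reaches accuracy $\epsilon$ in $O(1/\epsilon^{1/3})$ iterations with exact or finite-difference Hessians. The exponent has since been lowered to $2/7$, and this rate is usually called optimal.

That optimality has a restricted meaning. The lower bounds behind it let the dimension grow with the number of iterations. For a given problem the dimension is fixed, and the bounds stop growing after about $d$ iterations. From then on the rate $1/\epsilon^{2/7}$ is not optimal, because cutting-plane methods converge linearly using gradients alone. A Hessian contains about $d/2$ times as many numbers as a gradient, so one might expect a second-order method to do much better than cutting planes, particularly if it may query at random points. The basic question is therefore the following.
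\begin{quote}
\textsf{In a given dimension and at a given accuracy, how many iterations does the best second-order method need, and can it be run without knowing the smoothness of $f$?}
\end{quote}
We answer this question up to constant factors, and we do so for methods of every order.

\subsection{Related Work}
Nesterov \cite{Nes08} accelerated the cubic regularization of Newton's method to $O(1/\epsilon^{1/3})$ iterations. Monteiro and Svaiter \cite{MS} reached the exponent $2/7$ up to a logarithm, and \cite{Gas} extended this to the exponent $2/(3p+1)$ for methods of order $p$. The logarithm was removed by Kovalev and Gasnikov \cite{KG} and by Carmon et al.\ \cite{Car22}, whose second-order method is also adaptive. Recent work treats inexact Hessians \cite{Chen,Agaf}, infrequently updated Hessians \cite{Zhang}, and iterations with a single linear solve \cite{Doi}. All these rates are polynomial in $1/\epsilon$. The center-of-gravity method of Levin and Newman (see \cite[Section 2.1]{Bub}) needs $O(d\log(V/\epsilon))$ gradients, where $V$ is the variation of $f$ over the initial region. It does not exploit smoothness. Bubeck and Lee \cite{BL} explored combinations of the two families of methods.

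For nonsmooth functions, the complexity as a joint function of dimension and accuracy goes back to Nemirovski and Yudin \cite{NY}, who also studied first-order methods for smooth functions in fixed dimension. Braun, Guzm\'an and Pokutta \cite{BGP} proved tight nonsmooth lower bounds for randomized algorithms and arbitrary local oracles. For higher-order methods, Arjevani, Shamir and Shiff \cite{ASS} established the exponent $2/(3p+1)$ for deterministic algorithms in high dimension. Agarwal and Hazan \cite{AH} and Garg et al.\ \cite{Garg} treated randomized algorithms; the latter match this exponent up to logarithms, in a dimension polynomially larger than the number of calls. Closest to our lower bound is the work of Loginov et al.\ \cite{Log}, which gives randomized higher-order bounds on $\ell_1$-balls and simplices in dimension linear in the number of calls. We know of no lower bound for higher-order methods that matches the upper bounds once the number of calls is much larger than $d$.

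Several of our tools come from this literature. The scheme keeps a piecewise linear model and queries between the best point and a center, as in Lan's accelerated bundle-level method \cite{Lan}. Steps of prescribed radius were accelerated in \cite{Car20}, and geometric centers of localization sets drive the recent methods of \cite{MG,Log}. The lower bound combines nested intervals \cite{NY}, random offsets that break ties \cite{BGP}, and local smoothing \cite{GN,AH}.

\subsection{Contributions}
Let $\beta>0$ be the order of smoothness: $\beta=1$ means an $L$-Lipschitz gradient, $\beta=2$ an $L$-Lipschitz Hessian, and fractional values mean H\"older derivatives. Let $R$ bound the distance to a minimizer, and define
\begin{equation}\label{Def:N}
Q=\frac{LR^{\beta+1}}{\epsilon},\qquad b=\frac{3\beta+1}{2},\qquad
\NCal_\beta(d,Q)=\min\{Q^{1/b},d\}\left(1+\log_+\frac{Q}{d^{\,b}}\right).
\end{equation}
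Our main result is that \emph{for all $d\ge1$ and $Q\ge1$, the deterministic and randomized oracle complexities of \eqref{Prob:main} are both $\Theta(\NCal_\beta(d,Q))$}, with constants depending only on $\beta$ (Theorems \ref{Thm:Upper} and \ref{Thm:Lower}). For $Q\le d^{\,b}$ this is the known dimension-free rate. The main novelty is the range $Q>d^{\,b}$, where both sides of the estimate are needed. The lower bounds quoted above give at most $\Omega(d)$ there. The better of acceleration and cutting planes is also insufficient: at $Q=(d\log d)^{b}$ both give $d\log d$ calls, while the true order is $d\log\log d$.

The upper bound comes from one scheme with one potential function, covering both ranges. Its trust-region radii are fixed in advance, so it has no regularization parameter to tune and no unsuccessful iterations to repeat. It adapts to the actual error of the local model (Theorem \ref{Thm:Rate}), including errors in the Hessian (Theorem \ref{Thm:Inexact}).

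We also settle the two classes closest to those of \cite{JLZ}. If the gradient is $L_g$-Lipschitz and the Hessian is $L_h$-Lipschitz, the complexity is
\begin{equation}\label{Eqn:Both}
\Theta\left(\min\left\{\NCal_1(d,L_gR^2/\epsilon),\ \NCal_2(d,L_hR^3/\epsilon)\right\}\right).
\end{equation}
If $f$ is $\mu$-strongly convex with an $L$-Lipschitz Hessian, then for $LR\ge\mu$ and $\epsilon\le\mu^3/(16L^2)$ it is
\begin{equation}\label{Eqn:SC}
\Theta\left(\NCal_2(d,LR/\mu)+\log\log\frac{\mu^3}{L^2\epsilon}\right).
\end{equation}
Finally, we show that gradients alone are optimal on the class $\beta=2$ as soon as $Q\ge d^4$ (Proposition \ref{Prop:Gradient}).

These are statements about oracle calls. The scheme computes centers of explicit log-concave densities, which is more expensive than a Newton step, and we make no claim about its practical speed.

\subsection{Notations and Organization}
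Bold lower case letters are vectors. The symbol $\|\cdot\|$ is the Euclidean norm of a vector, or the induced norm of a matrix or multilinear form. We write $t_+=\max\{t,0\}$ and $\log_+t=(\log t)_+$. The starting point is the origin.

Section \ref{Sec:Frame} gives the assumptions and the scheme. Sections \ref{Sec:Exact} and \ref{Sec:Inexact} analyze it with exact derivatives and with inexact Hessians. Section \ref{Sec:Lower} proves the lower bounds. Three technical proofs are in the appendix.

\section{A Unified Acceleration Framework}\label{Sec:Frame}
\subsection{Assumptions}
\begin{definition}
Let $\beta>0$, $p=\lceil\beta\rceil$ and $\nu=\beta+1-p\in(0,1]$. The class $\FCal_\beta(L,R)$ consists of the convex functions $f\in C^p(\br^d)$ that have a minimizer $\x^*$ with $\|\x^*\|\le R$ and satisfy
\[
\|\nabla^pf(\x)-\nabla^pf(\y)\|\le L\|\x-\y\|^\nu\qquad\text{for all }\x,\y\in\br^d .
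\]
A point $\x$ is $\epsilon$-optimal if $f(\x)-f^*\le\epsilon$.
\end{definition}

\begin{definition}
An oracle is \emph{local} if its answer at $\x$ is the same for any two functions that agree in a neighborhood of $\x$. An algorithm \emph{solves} a class in $T$ calls if, for every function in the class, one of its first $T$ queries is $\epsilon$-optimal with probability at least $2/3$.
\end{definition}

Thus the output is counted as a query, and always $T\ge1$. Our algorithms are deterministic and use derivatives up to order $p$. Our lower bounds hold for every local oracle. We will use that $\NCal_\beta(d,Q)$ is strictly increasing in $Q$ and that
\begin{equation}\label{Eqn:Nscale}
\NCal_\beta(d,CQ)\le C^{1/b}(1+\log C)\,\NCal_\beta(d,Q)\qquad\text{for }C\ge1 .
\end{equation}

\subsection{Framework}
The scheme accesses $f$ through a procedure $\textsf{Step}(\y,r)$, which approximately minimizes $f$ within distance $r$ of $\y$. Its quality is measured as follows.

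\begin{condition}\label{Cond:Step}
$\textsf{Step}(\y,r)$ returns $\s$ with $\|\s\|\le r$ such that, for some $\lambda\ge0$,
\[
\lambda(r-\|\s\|)=0\qquad\text{and}\qquad\|\nabla f(\y+\s)+\lambda\s\|\le\omega(r).
\]
Here $\omega\ge0$ is nondecreasing, and $\omega(tr)\le t^p\omega(r)$ for all $t\ge1$ and a known integer $p\ge1$. The function $\omega$ is \emph{not} known to the algorithm.
\end{condition}

If a model $q(\s)$ satisfies $\|\nabla f(\y+\s)-\nabla q(\s)\|\le\omega(r)$ for $\|\s\|\le r$, then every KKT point of $\min_{\|\s\|\le r}q(\s)$ meets Condition \ref{Cond:Step}. Convexity of $q$ is not needed. Taylor's formula gives the choices in Table \ref{tab:models}, each of which costs one oracle call at $\y$. In the second row we also use $0\preceq\nabla^2f\preceq L_g\BI$.

\begin{table}[h]
\centering
\begin{tabular}{llll}\toprule
Method & Model $q(\s)$ & Smoothness & $\omega(r)$\\\midrule
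Gradient ($p=1$) & $\s^\top\nabla f(\y)$ & $\FCal_\beta(L,R)$, $\beta\le1$ & $Lr^\beta$\\
Newton ($p=2$) & $\s^\top\nabla f(\y)+\frac12\s^\top\nabla^2f(\y)\s$ & constants $L_g$, $L_h$ & $\min\{L_gr,L_hr^2\}$\\
Tensor & $\sum_{i=1}^p\frac1{i!}\nabla^if(\y)[\s]^i$ & $\FCal_\beta(L,R)$, $\lceil\beta\rceil=p$ & $Lr^\beta$\\\bottomrule
\end{tabular}
\caption{Models for the procedure \textsf{Step}}\label{tab:models}
\end{table}

The framework in Table \ref{tab:frame} maintains a point $\x$ and a number $\Delta\ge f(\x)-f^*$. It improves them in stages $n=1,2,4,\ldots$, each of which is one call to the \textsf{Accelerated Cutting Subroutine (ACS)} of Algorithm \ref{Alg:ACS}. The parameters of stage $n$ are
\begin{equation}\label{Eqn:Param}
m=\min\{n,d\},\qquad \tau=\frac R{\sqrt m},\qquad \rho=3\tau\, e^{-(n-m)/d},\qquad T=11(p+1)n .
\end{equation}

\begin{table}[h]
\centering
\begin{tabular}{@{}l@{}}\toprule
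\textbf{Initialization:}\\
\quad Set $\x=\textsf{Step}(\mathbf 0,R)$, $\g=\nabla f(\x)$ and $\Delta=\g^\top\x+R\|\g\|$.\\[3pt]
\textbf{Phase I} (the momentum parameter $m$ grows):\\
\quad \textbf{for} $n=1,2,4,\ldots$ with $n\le d$ \textbf{do} $(\x,\Delta)\leftarrow\textsf{ACS}(\x,\Delta,n)$.\\[3pt]
\textbf{Phase II} ($m=d$ is fixed and the resolution $\rho$ shrinks exponentially):\\
\quad \textbf{for} the remaining powers of two $n$ \textbf{do} $(\x,\Delta)\leftarrow\textsf{ACS}(\x,\Delta,n)$.\\[3pt]
Stop as soon as $\Delta\le\epsilon$.\\\bottomrule
\end{tabular}
\caption{The unified framework}\label{tab:frame}
\end{table}

We call $\cc$ a \emph{center} of a probability measure if every closed half-space containing $\cc$ has measure at least $1/3$. By Gr\"unbaum's theorem for log-concave densities \cite[Lemma 5.12]{LV}, every half-space containing the mean of such a density has measure at least $1/e$. Hence the mean is a center. The slack between $1/3$ and $1/e$ leaves room for approximating the mean by sampling, as in \cite{BV,LV}. Finding a center requires no oracle calls.

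\begin{algorithm}[h]
\caption{Accelerated Cutting Subroutine $\textsf{ACS}(\x,\Delta,n)$}\label{Alg:ACS}
\begin{algorithmic}
\STATE Take $m,\tau,\rho,T$ from \eqref{Eqn:Param}. Let $\gamma$ be the Gaussian measure $N(\mathbf 0,\tau^2\BI)$.
\STATE Set $\x_0=\x$, $h_0(\w)\equiv\Delta$ and $E=0$.
\FOR{$k=0,1,\ldots,T-1$}
\STATE Let $\Phi_k=\int(h_k)_+^m\,d\gamma$. If $\Phi_k=0$, \textbf{break}.
\STATE Let $\cc_k$ be a center of the probability measure $\Phi_k^{-1}(h_k)_+^m\,d\gamma$.
\STATE Set $\y_k=\x_k+\frac1m(\cc_k-\x_k)$, \ $\s_k=\textsf{Step}(\y_k,\rho/m)$, \ $\z_k=\y_k+\s_k$ \ and \ $\g_k=\nabla f(\z_k)$.
\STATE Let $\x_{k+1}$ be whichever of $\x_k,\z_k$ has the smaller value, and set $D_k=f(\x_k)-f(\x_{k+1})$.
\STATE Set $h_{k+1}(\w)=\min\left\{h_k(\w)-D_k,\ (m-1)D_k-\g_k^\top(\w-\cc_k)\right\}$.
\STATE Set $E\leftarrow\max\{E,\ \rho\|\g_k\|+m\,\g_k^\top\s_k\}$.
\ENDFOR
\RETURN the last iterate $\x^+$ and $\Delta^+=E+\Delta\exp\left((n-T/5)/m\right)$.
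\end{algorithmic}
\end{algorithm}

The value $h_k(\w)$ is an estimate of the gap $f(\x_k)-f^*$ under the hypothesis that the minimizer is near $\w$. Each $h_k$ is concave and at most $\Delta$. So the measure in Algorithm \ref{Alg:ACS} is log-concave, and the center $\cc_k$ exists.

\section{Accelerated Methods with Exact Derivatives}\label{Sec:Exact}
\subsection{The Convex Case}
In this subsection $f$ is convex and differentiable, with a minimizer $\x^*$ such that $\|\x^*\|\le R$.

\subsubsection{Sketch of the Proof}
\begin{center}
\shadowbox{\begin{minipage}{5.8in}
\textbf{Proof Outline:}
\begin{enumerate}
\item Every iteration reduces the potential $\Phi_k$ by a constant factor, whether or not the objective decreases (Lemma \ref{Lem:Contract}).
\item On a polyhedron around $\x^*$, the function $h_k$ is at least the gap minus $E$ (Lemma \ref{Lem:Invariant}).
\item This polyhedron has large Gaussian measure (Lemma \ref{Lem:Mass}). Hence a small potential certifies a small gap (Lemma \ref{Lem:Cert}).
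\item The error $E$ is controlled by the accuracy of the local model (Lemma \ref{Lem:Error}).
\item An induction over the stages gives the rate and the complexity (Theorems \ref{Thm:Rate} and \ref{Thm:Upper}).
\end{enumerate}
\end{minipage}}
\end{center}

\subsubsection{Bounding the Progress of a Stage}
Fix a stage whose input satisfies $\Delta\ge f(\x)-f^*$. Let $T'\le T$ be the number of iterations completed, and let $E$ denote the final value of that variable.

\begin{lemma}\label{Lem:Contract}
We have $\Phi_{k+1}\le0.79\,\Phi_k$ for $k<T'$. Consequently $\Phi_{T'}\le0.79^T\Delta^m$.
\end{lemma}
\begin{proof}
Since $D_k\ge0$, we have $h_{k+1}\le h_k$ everywhere. Consider the set $\{\w:\g_k^\top(\w-\cc_k)\ge0\}$. A minimum of two numbers is at most any convex combination of them, so on this set
\[
h_{k+1}\le\left(1-\frac1m\right)(h_k-D_k)+\frac1m(m-1)D_k=\left(1-\frac1m\right)h_k .
\]
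Thus $(h_{k+1})_+^m\le e^{-1}(h_k)_+^m$ there. Because $\cc_k$ is a center, this set carries at least one third of the integral $\Phi_k$. Therefore
\[
\Phi_{k+1}\le\left(1-\tfrac13(1-e^{-1})\right)\Phi_k\le0.79\,\Phi_k .
\]
Finally $\Phi_0=\Delta^m$, and $\Phi_{T'}=0$ if $T'<T$.
\end{proof}

Define the polyhedron
\[
S=\left\{\w:\ |\g_k^\top(\w-\x^*)|\le\rho\|\g_k\|\ \text{ for all }k<T'\right\}.
\]

\begin{lemma}\label{Lem:Invariant}
For all $k\le T'$ and $\w\in S$, we have $h_k(\w)\ge f(\x_k)-f^*-E$.
\end{lemma}
\begin{proof}
The claim holds for $k=0$. Assume it for some $k<T'$. Then $h_k(\w)-D_k\ge f(\x_{k+1})-f^*-E$, so it remains to bound the second term in $h_{k+1}$. Let $\vv=\x_k+\frac1m(\x^*-\x_k)$, so that $\vv-\z_k=\frac1m(\x^*-\cc_k)-\s_k$. By convexity,
\[
f(\x_{k+1})+\g_k^\top\left(\tfrac1m(\x^*-\cc_k)-\s_k\right)\le f(\z_k)+\g_k^\top(\vv-\z_k)\le f(\vv)\le\left(1-\tfrac1m\right)f(\x_k)+\tfrac1mf^* .
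\]
Multiplying by $m$ and rearranging gives
\[
(m-1)D_k-\g_k^\top(\x^*-\cc_k)\ge f(\x_{k+1})-f^*-m\,\g_k^\top\s_k .
\]
Replacing $\x^*$ by $\w\in S$ lowers the left side by at most $\rho\|\g_k\|$. Since $\rho\|\g_k\|+m\,\g_k^\top\s_k\le E$, the claim follows.
\end{proof}

\begin{lemma}\label{Lem:Mass}
We have $\gamma(S)\ge e^{-n}\,0.997^T$.
\end{lemma}
The proof is in Appendix \ref{App:Mass}.

\begin{lemma}\label{Lem:Cert}
The output of the stage satisfies $f(\x^+)-f^*\le\Delta^+$.
\end{lemma}
\begin{proof}
By Lemmas \ref{Lem:Contract} and \ref{Lem:Invariant},
\[
\left(f(\x^+)-f^*-E\right)_+^m\,\gamma(S)\le\Phi_{T'}\le0.79^T\Delta^m .
\]
Apply Lemma \ref{Lem:Mass}, use $0.79/0.997\le e^{-1/5}$, and take $m$-th roots.
\end{proof}

So far we have used only convexity. Smoothness enters through the next lemma.

\begin{lemma}\label{Lem:Error}
Let $\rho>0$ and $m\ge1$, and let $\s=\textsf{Step}(\y,\rho/m)$ satisfy Condition \ref{Cond:Step}. Then $\g=\nabla f(\y+\s)$ satisfies
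\[
\rho\|\g\|+m\,\g^\top\s\le2\rho\,\omega(\rho/m).
\]
\end{lemma}
\begin{proof}
Write $\g=-\lambda\s+\e$ with $\|\e\|\le\omega(\rho/m)$. Then
\[
\rho\|\g\|+m\,\g^\top\s\le\lambda\|\s\|\left(\rho-m\|\s\|\right)+\left(\rho+m\|\s\|\right)\|\e\| .
\]
The first term vanishes by complementarity, and $m\|\s\|\le\rho$.
\end{proof}

\subsubsection{Iteration Complexity}
We now attach the subscript $n$ to the parameters and outputs of stage $n$.

\begin{theorem}\label{Thm:Rate}
Under Condition \ref{Cond:Step}, the output of stage $n$ satisfies
\[
f(\x_n)-f^*\le\Delta_n\le4\rho_n\,\omega(\rho_n/m_n).
\]
With the models of Table \ref{tab:models}, at most $44(p+1)n$ oracle calls have been made by the end of that stage.
\end{theorem}
\begin{proof}
At the initialization, $f(\x)-f^*\le\g^\top(\x-\x^*)\le\Delta$. Lemma \ref{Lem:Cert} then gives the first inequality at every stage.

Put $B_n=2\rho_n\omega(\rho_n/m_n)$. By Lemma \ref{Lem:Error}, stage $n$ has $E\le B_n$. Since $n-T/5\le-1.7(p+1)n$, a stage with input $\Delta$ returns
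\begin{equation}\label{Eqn:Rec}
\Delta_n\le B_n+e^{-1.7(p+1)n/m_n}\,\Delta .
\end{equation}
Lemma \ref{Lem:Error} with $\rho=R$ and $m=1$ shows that the initial $\Delta$ is at most $2R\,\omega(R)\le B_1$. Hence $\Delta_1\le2B_1$.

Let $n\ge2$ and assume $\Delta_{n/2}\le2B_{n/2}$. By \eqref{Eqn:Param}, we have $m_n\le2m_{n/2}$, and the ratio $t=\rho_{n/2}/\rho_n$ satisfies $1\le t\le\sqrt2\,e^{n/(2m_n)}$. The growth condition on $\omega$ yields
\[
B_{n/2}\le t\,(2t)^pB_n\le2^{(3p+1)/2}\,e^{(p+1)n/(2m_n)}B_n .
\]
Substituting into \eqref{Eqn:Rec} and using $n\ge m_n$, we obtain
\[
\Delta_n\le\left(1+\left(2^{3/2}e^{-1.2}\right)^{p+1}\right)B_n\le2B_n .
\]
The initialization and each iteration make two calls. The total is thus at most $2+22(p+1)(2n-1)\le44(p+1)n$.
\end{proof}

\begin{theorem}\label{Thm:Upper}
Suppose Condition \ref{Cond:Step} holds with $\omega(r)=Lr^\beta$ and $0<\beta\le p$. Then
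\begin{equation}\label{Eqn:Rate}
f(\x_n)-f^*\le\Delta_n\le\frac{4\cdot3^{\beta+1}LR^{\beta+1}}{\min\{n,d\}^{(3\beta+1)/2}}\ \exp\left(-\frac{(\beta+1)(n-d)_+}d\right).
\end{equation}
In particular, for $Q\ge1$ the framework solves $\FCal_\beta(L,R)$ in $O(\NCal_\beta(d,Q))$ calls, without knowing $L$ or $\nu$.
\end{theorem}
\begin{proof}
Inequality \eqref{Eqn:Rate} is Theorem \ref{Thm:Rate} with \eqref{Eqn:Param} substituted. Let $Q'=4\cdot3^{\beta+1}Q$, and let $n$ be the first power of two with $n\ge\NCal_\beta(d,Q')$. If $Q'\le d^{\,b}$, then $\min\{n,d\}^b\ge Q'$. Otherwise $n\ge d$ and $e^{-(n-d)/d}\le d^{\,b}/Q'$. In both cases \eqref{Eqn:Rate} gives $\Delta_n\le\epsilon$. The number of calls is at most $88(p+1)\NCal_\beta(d,Q')$, and \eqref{Eqn:Nscale} completes the proof.
\end{proof}

The Newton step satisfies the hypothesis of Theorem \ref{Thm:Upper} both with $(\beta,L)=(1,L_g)$ and with $(\beta,L)=(2,L_h)$. A single run therefore attains the upper bound in \eqref{Eqn:Both}.

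\subsection{Strongly Convex Case}
Let $\FCal_2^\mu(L,R)$ be the set of $f\in\FCal_2(L,R)$ with $\nabla^2f\succeq\mu\BI$. Write
\[
\kappa=\frac{LR}\mu,\qquad\Lambda=\frac{\mu^3}{L^2\epsilon}.
\]
We restart the framework until Newton's method converges quadratically. The restart schedule below uses $\mu$ and $L$.

\begin{theorem}\label{Thm:SCUpper}
For $\kappa\ge1$ and $\Lambda\ge16$, the class $\FCal_2^\mu(L,R)$ can be solved deterministically in $O(\NCal_2(d,\kappa)+\log\log\Lambda)$ calls to a second-order oracle.
\end{theorem}
\begin{proof}
A point with gap at most $\mu(R/t)^2/2$ lies within $R/t$ of $\x^*$. By Theorem \ref{Thm:Upper}, we can therefore divide $R$, and with it $\kappa$, by any $t\ge1$ using $O(\NCal_2(d,2\kappa t^2))$ calls. We then move the origin to the new point.

If $\kappa>d^{7/2}$, do this once with $t=\kappa/d^{7/2}$. The cost is $O(d(1+\log(2t^3)))=O(\NCal_2(d,\kappa))$, and afterwards $\kappa=d^{7/2}$. Next use $t=2$ until $\kappa\le1$. By \eqref{Eqn:Nscale}, a halving from the value $\kappa'\le d^{7/2}$ costs $O((\kappa')^{2/7})$. These costs sum to $O(\min\{\kappa^{2/7},d\})$.

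Now run Newton's method, with iterates $\x_i$, and put $\kappa_i=L\|\x_i-\x^*\|/\mu$. The standard estimate $\kappa_{i+1}\le\kappa_i^2/2$ and $\kappa_0\le1$ give $\kappa_i\le2^{1-2^i}$. Moreover,
\[
\|\nabla f(\x_{i+1})\|\le\frac L2\|\x_{i+1}-\x_i\|^2\le2L\|\x_i-\x^*\|^2 .
\]
Hence $f(\x_{i+1})-f^*\le\|\nabla f(\x_{i+1})\|^2/(2\mu)\le2\kappa_i^4\mu^3/L^2$. This is at most $\epsilon$ after $O(\log\log\Lambda)$ steps.
\end{proof}

\section{Accelerated Methods with Inexact Hessians}\label{Sec:Inexact}
Throughout this section $f\in\FCal_2(L,R)$. We allow errors in both the Hessian and the solution of the subproblem. Suppose $\textsf{Step}(\y,r)$ uses a symmetric matrix $H$ and returns $\s$ with $\|\s\|\le r$ such that, for some $\lambda\ge0$,
\begin{equation}\label{Eqn:Inexact}
\|H-\nabla^2f(\y)\|\le\delta_H+\frac{Lr}2,\qquad\|\nabla f(\y)+H\s+\lambda\s\|\le\kappa_\theta r^2,\qquad\lambda(r-\|\s\|)=0 .
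\end{equation}

\begin{theorem}\label{Thm:Inexact}
Under \eqref{Eqn:Inexact}, with $p=2$ and $m=\min\{n,d\}$, the output of stage $n$ satisfies
\[
f(\x_n)-f^*\le\left(\frac{36\,\delta_HR^2}{m^2}+\frac{108\,(L+\kappa_\theta)R^3}{m^{7/2}}\right)e^{-2(n-m)/d}.
\]
\end{theorem}
\begin{proof}
Since $\|\nabla f(\y+\s)-\nabla f(\y)-\nabla^2f(\y)\s\|\le Lr^2/2$, Condition \ref{Cond:Step} holds with $\omega(r)=\delta_Hr+(L+\kappa_\theta)r^2$. Apply Theorem \ref{Thm:Rate}.
\end{proof}

For $n\le d$ this has the form of the optimal bound of \cite{Chen}. The theorem covers finite differences. Let $H$ be the symmetric part of the matrix with columns $(\nabla f(\y+t\e_j)-\nabla f(\y))/t$, where $\e_1,\ldots,\e_d$ is the standard basis. Each column has error at most $Lt/2$, so
\begin{equation}\label{Eqn:FD}
\|H-\nabla^2f(\y)\|\le L\sqrt d\,t/2 .
\end{equation}
Taking $t=r/\sqrt d$ gives \eqref{Eqn:Inexact} with $\delta_H=0$. As $r$ is known in advance, the search for a difference stepsize in \cite{JLZ} is not needed.

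When $Q$ is large, one such matrix is enough. The following is a simple consequence of the center-of-gravity method. We record it because the lower bound shows that it cannot be improved.

\begin{proposition}\label{Prop:Gradient}
Given $L$ and $R$, the class $\FCal_2(L,R)$ can be solved with $O(d\log(2+Q))$ evaluations of $f$ and $\nabla f$. For $Q\ge d^4$ this is $O(\NCal_2(d,Q))$.
\end{proposition}
\begin{proof}
Form $H$ at the origin with $t=R/\sqrt d$, and replace its negative eigenvalues by zero. By \eqref{Eqn:FD}, the result is within $LR$ of $\nabla^2f(\mathbf 0)$. Thus the convex function $q(\x)=f(\mathbf 0)+\x^\top\nabla f(\mathbf 0)+\frac12\x^\top H\x$ satisfies $|f-q|\le LR^3$ on the ball $B$ of radius $R$. The convex body
\[
K=\left\{\x\in B:\ q(\x)\le\min_Bq+2LR^3\right\}
\]
contains $\x^*$, and $f\le f^*+4LR^3$ on $K$. After $T$ calls, the center-of-gravity method on $K$ has error at most $4LR^3(1-1/e)^{T/d}$ \cite[Theorem 2.1]{Bub}. Finally, $Q\ge d^4$ implies $\log(Q/d^{7/2})\ge\frac18\log Q$.
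\end{proof}

\section{Lower Bounds}\label{Sec:Lower}
\subsection{The Convex Case}
\subsubsection{Sketch of the Proof}
The hard function hides $K$ nested intervals in each of $n$ coordinates. It is a smoothed maximum of $nK$ pieces, one per interval.

\begin{center}
\shadowbox{\begin{minipage}{5.8in}
\textbf{Proof Outline:}
\begin{enumerate}
\item A query gives information only about the pieces that are nearly maximal there (Lemma \ref{Lem:Local}).
\item The radii are random, so near-ties are rare. On average a query exposes at most two new pieces (Lemma \ref{Lem:Few}).
\item The midpoints are random, so pieces can seldom be skipped. A successful algorithm exposes a constant fraction of them (Lemma \ref{Lem:Many}).
\item The smoothing costs no extra factor in the dimension (Lemma \ref{Lem:Smooth}), and rescaling gives the result (Theorem \ref{Thm:Lower}).
\end{enumerate}
\end{minipage}}
\end{center}

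\subsubsection{The Hard Function}
Fix positive integers $n\le d$, $K$ and $p$. Set
\[
\ell_k=36^{-k},\qquad a_k=2^{-k}\ell_k=72^{-k},\qquad\delta=\frac{a_K}{4n}.
\]
For $1\le j\le n$ and $1\le k\le K$, draw independent variables $\xi_{jk}$ uniform on $[-\frac12,\frac12]$ and $\eta_{jk}$ uniform on $[0,1]$. Define $\theta_{j0}=0$ and $\theta_{jk}=\theta_{j,k-1}+\ell_{k-1}\xi_{jk}$. Summing a geometric series shows that
\begin{equation}\label{Eqn:Nested}
|\theta_{jl}-\theta_{jk}|\le0.52\,\ell_k\qquad\text{for }0\le k\le l\le K .
\end{equation}
The \emph{pieces} and their maximum are
\[
u_{jk}(\x)=2^{-k}\left(|x_j-\theta_{jk}|-\ell_k(1+\eta_{jk})\right),\qquad U(\x)=\max\Bigl\{0,\ \max_{j,k}u_{jk}(\x)\Bigr\}.
\]
These functions are convex and $\frac12$-Lipschitz in the $\ell_\infty$-norm.

Fix an even function $\psi\in C_c^\infty(-1,1)$ with $\int\psi^2=1$. Let $\zeta^1,\ldots,\zeta^p$ be independent random vectors in $\br^d$ whose coordinates are independent with density $\psi^2$. With the expectation taken over these vectors only, put
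\[
f(\x)=\EE\,U\left(\x+\frac\delta p(\zeta^1+\cdots+\zeta^p)\right).
\]
Then $f$ is convex, and $f\ge U\ge0$ by Jensen's inequality. Let $\x^*=(\theta_{1K},\ldots,\theta_{nK},0,\ldots,0)$. By \eqref{Eqn:Nested} and $\delta\le\ell_K/4$, every piece is nonpositive within $\ell_\infty$-distance $\delta$ of $\x^*$. Hence $f(\x^*)=f^*=0$, and $\|\x^*\|\le\sqrt n$.

\begin{lemma}\label{Lem:Smooth}
The function $f$ is infinitely differentiable. There is a constant $A$, depending only on $p$, such that for $0<\beta\le p$ we have $f\in\FCal_\beta\left(2(A/\delta)^\beta,\sqrt n\right)$.
\end{lemma}
The proof is in Appendix \ref{App:Smooth}.

For a set $\PCal$ of pieces, let $U_{-\PCal}$ and $f_{-\PCal}$ be the functions obtained by deleting those pieces from the maximum. We call a piece $P$ \emph{visible} at $\x$ if $u_P(\x)\ge U(\x)-2\delta$.

\begin{lemma}\label{Lem:Local}
If no piece of $\PCal$ is visible at $\x$, then $U_{-\PCal}(\x)=U(\x)$, and $f_{-\PCal}=f$ in a neighborhood of $\x$.
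\end{lemma}
\begin{proof}
The first claim is immediate. If $\|\x'-\x\|_\infty\le2\delta$ and $P\in\PCal$, then
\[
u_P(\x')\le u_P(\x)+\delta<U_{-\PCal}(\x)-\delta\le U_{-\PCal}(\x').
\]
So $U(\x')=U_{-\PCal}(\x')$. The smoothing moves each coordinate by at most $\delta$, and therefore $f=f_{-\PCal}$ within $\ell_\infty$-distance $\delta$ of $\x$.
\end{proof}

\subsubsection{Bounding the Number of Exposed Pieces}
Fix a local oracle and a deterministic algorithm, and let $\x^1,\ldots,\x^T$ be its queries on $f$. A piece is \emph{exposed} if it is visible at one of these queries. By Lemma \ref{Lem:Local}, the queries on $f$ and on $f_{-\PCal}$ coincide up to and including the first one at which a piece of $\PCal$ is visible.

\begin{lemma}\label{Lem:Few}
The expected number of exposed pieces is at most $2T$.
\end{lemma}
\begin{proof}
Let $P=(j,k)$ be exposed, and let $t$ be the first time it is visible. One possibility is $u_P(\x^t)>U_{-P}(\x^t)$. For each $t$ this holds for at most one piece, so at most $T$ pieces are of this kind.

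Otherwise, let $\tilde\x^1,\ldots,\tilde\x^T$ be the queries on $f_{-P}$. Then $\x^t=\tilde\x^t$, and
\begin{equation}\label{Eqn:Tie}
U_{-P}(\tilde\x^t)-2\delta\le u_P(\tilde\x^t)\le U_{-P}(\tilde\x^t).
\end{equation}
Condition on all the random variables except $\eta_{jk}$. This determines $U_{-P}$ and all the points $\tilde\x^t$, while $u_P(\tilde\x^t)$ is uniform on an interval of length $a_k$. So for each $t$, the event \eqref{Eqn:Tie} has probability at most $2\delta/a_k$. Summing over $t$, $j$ and $k$, the expected number of pieces of the second kind is at most
\[
Tn\sum_{k=1}^K\frac{2\delta}{a_k}\le\frac{4Tn\delta}{a_K}=T .\qedhere
\]
\end{proof}

\begin{lemma}\label{Lem:Many}
Suppose that with probability at least $2/3$ some query satisfies $f(\x^t)\le a_K$. Then each piece is exposed with probability at least $1/3$.
\end{lemma}
\begin{proof}
Fix $P=(j,k)$ and let $\PCal=\{(j,l):l\ge k\}$. For $l>k$, inequality \eqref{Eqn:Nested} gives
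\[
u_{jk}(\x)\ge2^{-k}\left(|x_j-\theta_{jl}|-3\ell_k\right)\ge2^{l-k}u_{jl}(\x)-3a_k .
\]
In particular $u_{jl}(\x)\ge3a_k$ implies $u_{jk}(\x)\ge u_{jl}(\x)$. Since $2\delta\le a_k$, we conclude:
\begin{equation}\label{Eqn:Dominate}
\text{if }U(\x)>4a_k\text{ and some piece of }\PCal\text{ is visible at }\x,\text{ then }P\text{ is visible at }\x .
\end{equation}

Let $\tilde\x^1,\ldots,\tilde\x^T$ be the queries on $f_{-\PCal}$. Let $\tilde t$ be the first time with $U_{-\PCal}(\tilde\x^{\tilde t})\le4a_k$, if there is one. These objects do not depend on $\xi_{jk}$.

Assume that some query has $f\le a_K$ and that $P$ is not exposed. As $U\le f$, there is a first time $t$ with $U(\x^t)\le4a_k$. By \eqref{Eqn:Dominate}, no piece of $\PCal$ is visible before time $t$. Hence the two runs have the same first $t$ queries, and $U_{-\PCal}=U>4a_k$ at the first $t-1$ of them. Also $U_{-\PCal}(\x^t)\le U(\x^t)\le4a_k$. It follows that $t=\tilde t$. Now $u_{jk}(\x^t)\le4a_k$ gives
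\[
\bigl|\tilde x^{\tilde t}_j-\theta_{jk}\bigr|\le6\ell_k .
\]
Given all the variables except $\xi_{jk}$, the point $\theta_{jk}$ is uniform on an interval of length $36\ell_k$. So the last event has probability at most $1/3$, and $P$ is exposed with probability at least $2/3-1/3$.
\end{proof}

Under the hypothesis of Lemma \ref{Lem:Many}, the two lemmas give
\begin{equation}\label{Eqn:nK}
T\ge nK/6 .
\end{equation}

\subsubsection{Oracle Complexity}
We state the bound for an intersection of classes, so that it covers \eqref{Eqn:Both} as well.

\begin{theorem}\label{Thm:Lower}
Let $\beta_1,\ldots,\beta_J>0$, and suppose $Q_i=L_iR^{\beta_i+1}/\epsilon\ge1$ for each $i$. For every $d$ and every local oracle, a randomized algorithm that solves $\bigcap_i\FCal_{\beta_i}(L_i,R)$ in $T$ calls has
\[
T\ge c\,\min_i\NCal_{\beta_i}(d,Q_i),
\]
where $c>0$ depends only on $\beta_1,\ldots,\beta_J$.
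\end{theorem}
\begin{proof}
Let $N\ge1$ be an integer. Use the construction with $n=\min\{N,d\}$, $K=\lceil N/d\rceil$ and $p=\max_i\lceil\beta_i\rceil$, so that $nK\ge N$. Define
\[
F(\x)=\frac\epsilon{a_K}\,f\left(\frac{\sqrt n}R\,\x\right).
\]
The $\epsilon$-optimal points of $F$ correspond to the points with $f\le a_K$. By Lemma \ref{Lem:Smooth} and $1/\delta=4n\cdot72^K$, for $0<\beta\le p$ we have
\[
F\in\FCal_\beta\left(\frac{\epsilon\,Q_\beta(N)}{R^{\beta+1}},\,R\right),\qquad\text{where }Q_\beta(N)=2(4A)^\beta\,n^{(3\beta+1)/2}\,72^{(\beta+1)K}.
\]
If $N\le d$, then $K=1$ and $Q_\beta(N)=O(N^b)$, so $\NCal_\beta(d,Q_\beta(N))=O(N)$ by \eqref{Eqn:Nscale}. If $N>d$, then $\NCal_\beta(d,Q_\beta(N))=O(dK)=O(N)$. Thus there is a constant $C$ with $\NCal_{\beta_i}(d,Q_{\beta_i}(N))\le CN$ for all $i$ and $N$.

Choose $N=\lfloor\min_i\NCal_{\beta_i}(d,Q_i)/C\rfloor$. If $N=0$, the theorem follows from $T\ge1$. Otherwise, strict monotonicity of $\NCal_{\beta_i}(d,\cdot)$ gives $Q_{\beta_i}(N)\le Q_i$ for every $i$. So every realization of $F$ belongs to the class. By averaging, some fixed value of the algorithm's random seed succeeds with probability at least $2/3$ over $F$. Then \eqref{Eqn:nK} gives $T\ge N/6$.
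\end{proof}

\subsection{Strongly Convex Case}
\begin{lemma}\label{Lem:LogLog}
Let $\kappa\ge1$ and $\Lambda\ge16$. For every $d$ and every local oracle, a randomized algorithm that solves $\FCal_2^\mu(L,R)$ needs $\Omega(\log\log\Lambda)$ calls.
\end{lemma}
The proof is in Appendix \ref{App:LogLog}.

\begin{theorem}\label{Thm:SCLower}
In the setting of Lemma \ref{Lem:LogLog}, the number of calls is $\Omega(\NCal_2(d,\kappa)+\log\log\Lambda)$.
\end{theorem}
\begin{proof}
Let $F\in\FCal_2(L,R)$ have a minimizer $\x^*$ with $\|\x^*\|\le R$, and put $G=F+\frac\mu2\|\cdot\|^2$. The minimizer of $G$ has norm at most $\|\x^*\|$, so $G\in\FCal_2^\mu(L,R)$. A local oracle for $G$ is a local oracle for $F$. Since $\kappa\ge1$, we have $\epsilon\le\mu R^2/16$. Therefore an $\epsilon$-optimal point $\x$ of $G$ satisfies
\[
F(\x)\le G(\x)\le G(\x^*)+\epsilon\le F(\x^*)+\mu R^2 .
\]
The algorithm thus solves $\FCal_2(L,R)$ to accuracy $\mu R^2$, for which $Q=\kappa$. Theorem \ref{Thm:Lower} gives $\Omega(\NCal_2(d,\kappa))$ calls, and Lemma \ref{Lem:LogLog} gives the other term.
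\end{proof}

Theorems \ref{Thm:SCUpper} and \ref{Thm:SCLower} together prove \eqref{Eqn:SC}. A doubly logarithmic term was obtained earlier in \cite{ASS}, for deterministic algorithms in high dimension.

\begin{thebibliography}{99}\small
\bibitem{Agaf} A. Agafonov, A. Ashabokov, A. D'yakonov, M. Tak\'a\v c, A. Gasnikov and D. Kamzolov. Optimal parameter-free second-order acceleration with inexact Hessians under generalized smoothness. arXiv:2609.32977, 2026.
\bibitem{AH} N. Agarwal and E. Hazan. Lower bounds for higher-order convex optimization. \emph{COLT}, 2018.
\bibitem{ASS} Y. Arjevani, O. Shamir and R. Shiff. Oracle complexity of second-order methods for smooth convex optimization. \emph{Math. Program.} 178, 2019.
\bibitem{BV} D. Bertsimas and S. Vempala. Solving convex programs by random walks. \emph{J. ACM} 51, 2004.
\bibitem{BGP} G. Braun, C. Guzm\'an and S. Pokutta. Lower bounds on the oracle complexity of nonsmooth convex optimization via information theory. \emph{IEEE Trans. Inform. Theory} 63, 2017.
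\bibitem{Bub} S. Bubeck. Convex optimization: algorithms and complexity. \emph{Found. Trends Mach. Learn.} 8, 2015.
\bibitem{BL} S. Bubeck and Y. T. Lee. Black-box optimization with a politician. \emph{ICML}, 2016.
\bibitem{Car22} Y. Carmon, D. Hausler, A. Jambulapati, Y. Jin and A. Sidford. Optimal and adaptive Monteiro--Svaiter acceleration. \emph{NeurIPS}, 2022.
\bibitem{Car20} Y. Carmon, A. Jambulapati, Q. Jiang, Y. Jin, Y. T. Lee, A. Sidford and K. Tian. Acceleration with a ball optimization oracle. \emph{NeurIPS}, 2020.
\bibitem{Chen} L. Chen, C. Liu, L. Luo, J. C. S. Lui and J. Zhang. Optimal convex optimization with inexact second-order oracles. arXiv:2607.24520, 2026.
\bibitem{Doi} N. Doikov. Primal acceleration of Newton's method. arXiv:2608.21359, 2026.
\bibitem{Garg} A. Garg, R. Kothari, P. Netrapalli and S. Sherif. Near-optimal lower bounds for convex optimization for all orders of smoothness. \emph{NeurIPS}, 2021.
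\bibitem{Gas} A. Gasnikov et al. Near optimal methods for minimizing convex functions with Lipschitz $p$-th derivatives. \emph{COLT}, 2019.
\bibitem{GN} C. Guzm\'an and A. Nemirovski. On lower complexity bounds for large-scale smooth convex optimization. \emph{J. Complexity} 31, 2015.
\bibitem{JLZ} B. Jiang, T. Lin and S. Zhang. A unified scheme to accelerate adaptive cubic regularization and gradient methods for convex optimization. arXiv:1710.04788, 2017.
\bibitem{KG} D. Kovalev and A. Gasnikov. The first optimal acceleration of high-order methods in smooth convex optimization. \emph{NeurIPS}, 2022.
\bibitem{Lan} G. Lan. Bundle-level type methods uniformly optimal for smooth and nonsmooth convex optimization. \emph{Math. Program.} 149, 2015.
\bibitem{Log} T. Loginov, A. Gasnikov, Y. Dorn, A. Shestakov, N. Tupitsa, O. Osmanov and D. Dvinskikh. The complexity of convex optimization with mismatched geometry. arXiv:2609.32910, 2026.
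\bibitem{LV} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30, 2007.
\bibitem{MG} D. Mart\'inez-Rubio and C. Guzm\'an. Stable movement for nondual Lipschitz convex optimization: efficiency and nearly optimal oracle rates. arXiv:2609.20701, 2026.
\bibitem{MS} R. D. C. Monteiro and B. F. Svaiter. An accelerated hybrid proximal extragradient method for convex optimization and its implications to second-order methods. \emph{SIAM J. Optim.} 23, 2013.
\bibitem{NY} A. Nemirovski and D. Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem{Nes08} Yu. Nesterov. Accelerating the cubic regularization of Newton's method on convex problems. \emph{Math. Program.} 112, 2008.
\bibitem{Sid} Z. \v Sid\'ak. Rectangular confidence regions for the means of multivariate normal distributions. \emph{J. Amer. Statist. Assoc.} 62, 1967.
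\bibitem{Zhang} X. Zhang, L. Chen, C. Liu and J. Zhang. Near-optimal convex optimization with lazy second-order oracles. arXiv:2610.03222, 2026.
\end{thebibliography}

\appendix
\section{Proofs in Section \ref{Sec:Exact} and Section \ref{Sec:Lower}}
\subsection{Proof of Lemma \ref{Lem:Mass}}\label{App:Mass}
Let $S_0=S-\x^*$, a set symmetric about the origin, and let $\sigma=\rho/3\le\tau$. Write $\varphi_t$ for the density of $N(\mathbf 0,t^2\BI)$. By symmetry,
\[
\gamma(S)=e^{-\|\x^*\|^2/(2\tau^2)}\int_{S_0}\cosh\left(\vv^\top\x^*/\tau^2\right)\varphi_\tau(\vv)\,d\vv\ \ge\ e^{-m/2}\int_{S_0}\varphi_\tau .
\]
Moreover $\varphi_\tau\ge(\sigma/\tau)^d\varphi_\sigma=e^{-(n-m)}\varphi_\sigma$ pointwise.

\v Sid\'ak's inequality \cite{Sid} states that centered, jointly Gaussian variables $G_k$ satisfy
\[
\PP(|G_k|\le t_k\text{ for all }k)\ge\prod_k\PP(|G_k|\le t_k).
\]
The set $S_0$ is an intersection of at most $T$ symmetric slabs of half-width $3\sigma$. Each has $N(\mathbf 0,\sigma^2\BI)$-measure at least $0.997$. Hence $\int_{S_0}\varphi_\sigma\ge0.997^T$, and $\gamma(S)\ge e^{-m/2-(n-m)}0.997^T\ge e^{-n}0.997^T$. \qed

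\subsection{Proof of Lemma \ref{Lem:Smooth}}\label{App:Smooth}
The function $f$ is a convolution of $U$ with smooth, compactly supported kernels, so it is smooth. Let $I=4\int(\psi')^2$ and $t=\delta/p$. Define the score vector $\mathbf u^l$ of $\zeta^l$ by $u^l_j=-2\psi'(\zeta^l_j)/\psi(\zeta^l_j)$. Its coordinates are independent, with mean zero and variance at most $I$. Therefore $\EE|\vv^\top\mathbf u^l|\le\sqrt I\,\|\vv\|$.

For bounded measurable $G$, differentiating the kernel gives
\[
\vv^\top\nabla_\x\,\EE\,G(\x+t\zeta^l)=t^{-1}\,\EE\left[G(\x+t\zeta^l)\,\vv^\top\mathbf u^l\right].
\]
Put one derivative on the Lipschitz function $U$ and one on each of the first $i\le p$ kernels. This yields
\[
\nabla^{i+1}f(\x)[\vv_0,\ldots,\vv_i]=t^{-i}\,\EE\left[\vv_0^\top\nabla U\Bigl(\x+t\sum_{l=1}^p\zeta^l\Bigr)\prod_{l=1}^i\vv_l^\top\mathbf u^l\right].
\]
Since $\|\nabla U\|\le1$ almost everywhere and the scores are independent, we get $\|\nabla^{i+1}f\|\le(A/\delta)^i$ for $0\le i\le p$, with $A=p\sqrt I$.

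Now let $i=\lceil\beta\rceil$ and $\nu=\beta+1-i$. Using the bounds on $\nabla^if$ and $\nabla^{i+1}f$, and the inequality $\min\{1,r\}\le r^\nu$,
\[
\|\nabla^if(\x)-\nabla^if(\y)\|\le2\left(\frac A\delta\right)^{i-1}\min\left\{1,\frac A\delta\|\x-\y\|\right\}\le2\left(\frac A\delta\right)^\beta\|\x-\y\|^\nu .
\]
Convexity and the bound on $\|\x^*\|$ were shown in Section \ref{Sec:Lower}. \qed

\subsection{Proof of Lemma \ref{Lem:LogLog}}\label{App:LogLog}
Under the scaling $f\mapsto(\mu^3/L^2)f(L\,\cdot/\mu)$, we may assume $\mu=L=1$, $R\ge1$ and $\epsilon=1/\Lambda$. We construct a function of the first coordinate $t$ and add $\sum_{j\ge2}x_j^2$ to it.

Fix a smooth function $\chi$, supported in $[-1,1]$, with $\chi(t)=t$ for $|t|\le\frac12$. Let $B\ge1$ bound $|\chi''|$ and $|\chi'''|$. Put $r_1=1/(16B)$ and $r_{k+1}=r_k^3$. Let $\xi_k$ be independent and uniform on $[-r_k^2/(2B),\,r_k^2/(2B)]$. Set $\theta_0=0$, $\theta_k=\theta_{k-1}+\xi_k$, and
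\[
J_k=[\theta_{k-1}-r_k,\ \theta_{k-1}+r_k],\qquad f_k(t)=t^2-2\sum_{i=1}^k\xi_i\,r_i\,\chi\left(\frac{t-\theta_{i-1}}{r_i}\right).
\]
Since $|\xi_k|+r_{k+1}<r_k/2$, the interval $J_{k+1}$ lies inside the middle half of $J_k$. On that middle half, $f_k(t)=(t-\theta_k)^2+\text{const}$.

The second and third derivatives of the $i$-th perturbation are at most $1$ in absolute value. They vanish outside $J_i$ and on its middle half, so different perturbations do not contribute at the same point. Hence $f_K''\ge1$ and $|f_K'''|\le1$, and the minimizer of $f_K$ is $\theta_K\in[-1,1]$. Thus the function belongs to the class.

Let $K\ge0$ be the largest integer with $r_{K+1}=r_1^{3^K}\ge\sqrt{2\epsilon}$. Then $K=\log_3\log\Lambda-O(1)$. (If there is no such integer, then $\Lambda=O(1)$ and there is nothing to prove.) By strong convexity, every $\epsilon$-optimal point has its first coordinate in $J_{K+1}$.

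As before, we may fix the algorithm's seed. Let $t_k$ be the first call whose first coordinate lies in $J_k$, so that $t_1\le t_2\le\cdots$. Outside $J_k$ we have $f_K=f_{k-1}$. Hence the queries up to and including call $t_k$ are those made on $f_{k-1}$, and they are independent of $\xi_k$. Consequently, for $1\le k\le K$,
\[
\PP(t_{k+1}=t_k\le T)\le\frac{2r_{k+1}}{r_k^2/B}=2Br_k .
\]
These probabilities sum to at most $4Br_1=1/4$. Since $t_{K+1}\le T$ with probability at least $2/3$, with positive probability we have $t_1<t_2<\cdots<t_{K+1}\le T$. Therefore $T\ge K+1=\Omega(\log\log\Lambda)$. \qed

\end{document}
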